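\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\epsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\alt}{\mathsf{alt}}
\newcommand{\cred}{\mathsf{cr}}
\newcommand{\Red}{\mathsf{Red}}
\newcommand{\Waste}{\mathsf{Waste}}
\newcommand{\ww}{\mathsf{w}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}

\title{Determining the Capacity Gap Between Interactive\\ and One-Way Communication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
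We determine, up to constant factors, the rate that is lost in protecting a two-party protocol against an $\eps$ fraction of oblivious adversarial errors, as a function of the protocol's average message length $\ell$.

Haeupler and Velingker showed that the one-way rate $1-\Theta(H(\eps))$ is achievable when $\ell=\Omega(\eps^{-6})$. We prove that the optimal loss is $\Theta(\sqrt\eps)$ for $\ell\le\eps^{-1/2}$, is $\Theta(\log(2\eps\ell^2)/\ell)$ for $\eps^{-1/2}\le\ell\le1/\eps$, and is $\Theta(H(\eps))$ for $\ell\ge1/\eps$. Thus the gap to one-way communication closes exactly at $\ell=\Theta(1/\eps)$. When $\ell=\omega(1/\eps)$ the loss is $(1+o(1))H(\eps)$, which matches Shannon's bound in the leading constant.

Our impossibility results settle two conjectures. The interactive capacity of the binary symmetric channel is $1-\Theta(\sqrt\eps)$, even for alternating protocols, as conjectured by Haeupler. Against a fully adaptive adversary, a loss of $\Omega(\sqrt\eps)$ is unavoidable however long the messages are, as suggested by Haeupler and Velingker.
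\end{abstract}

\section{Introduction}

This paper asks how much communication must be added to an interactive protocol to make it survive a small amount of noise, and how the answer depends on how interactive the protocol is.

\subsection{Error-Correcting Codes}
For a single message the question goes back to Shannon. If every bit is flipped independently with probability $\eps$, the best \emph{rate}, or ratio of message bits to transmitted bits, is $1-H(\eps)$. Here $H$ is the binary entropy function. If an adversary chooses an $\eps$ fraction of the bits to corrupt, the best rate is still $1-\Theta(H(\eps))$. In both cases the \emph{rate loss}, meaning one minus the rate, is of order $\eps\log(1/\eps)$.

\subsection{Interactive Communication}
In a conversation, each message depends on the earlier ones. A party cannot encode what it does not yet know it will say, and one misunderstanding can make everything after it irrelevant. Schulman~\cite{Sch92,Sch96} showed that every two-party protocol can nevertheless be protected against a constant fraction of errors at a constant rate.

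\subsection{Communication Rates of Interactive Coding Schemes}
Kol and Raz~\cite{KR13} achieved rate $1-O(\sqrt{H(\eps)})$ for alternating protocols under random errors. They also proved a matching impossibility result, which concerns a non-alternating protocol and simulations whose speaking order is fixed in advance. Haeupler~\cite{Hae14} showed that this barrier disappears if the protocol is alternating or the simulation may adapt its speaking order. He achieved rate $1-O(\sqrt\eps)$ against random errors and against \emph{oblivious} adversaries, who choose their errors in advance. Against fully adaptive adversaries he achieved $1-O(\sqrt{\eps\log\log(1/\eps)})$. He conjectured that both rates are optimal. To our knowledge, no bound beyond Shannon's $1-H(\eps)$ has been proved for random or oblivious errors in his setting.

Haeupler and Velingker~\cite{HV17} measured interactivity by the \emph{average message length} $\ell$. Their main theorem gives rate $1-\Theta(H(\eps))$ against oblivious adversaries when $\ell$ is at least a polynomial in $1/\eps$; the proof requires $\ell=\Omega(\eps^{-6})$. They also suggested that against a fully adaptive adversary, long messages may not help at all to beat $1-\Omega(\sqrt\eps)$.

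\subsection{Results}
Let $R(\eps,\ell)$ be the best rate at which all protocols with average message length at least $\ell$ can be simulated against an oblivious adversary with error fraction $\eps$. Throughout, $\eps$ is smaller than a suitable absolute constant, and all implied constants are absolute. Our main result determines the rate loss for every $\ell$.

\begin{theorem}\label{thm:main}
For every integer $\ell\ge1$,
\[
1-R(\eps,\ell)=\begin{cases}
\Theta(\sqrt\eps)&\text{if }\ell\le\eps^{-1/2},\\
\Theta\big(\log(2\eps\ell^2)/\ell\big)&\text{if }\eps^{-1/2}\le\ell\le1/\eps,\\
\Theta(H(\eps))&\text{if }\ell\ge1/\eps.
\end{cases}
\]
The coding schemes use only private randomness and simulate protocols of $n\ge\eps^{-6}$ rounds with probability at least $1-\exp(-\eps^6n)$. The impossibility results hold even with shared randomness.
\end{theorem}

So the hypothesis $\ell=\Omega(\eps^{-6})$ of~\cite{HV17} can be replaced by $\ell=\Omega(1/\eps)$, and by nothing weaker. Just above this threshold we also obtain the optimal leading constant, with the same guarantees on randomness and failure probability.

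\begin{theorem}\label{thm:constant}
Let $\beta=\eps+\log(2\ell)/\ell$. Then
\[
H(\eps)\le 1-R(\eps,\ell)\le H(\eps)+O\big(\sqrt{\beta H(\eps)}+\beta\big).
\]
In particular, $R(\eps,\ell)=1-(1+o(1))H(\eps)$ if $\eps\to0$ and $\eps\ell\to\infty$.
\end{theorem}

The rate $1-O(\sqrt\eps)$ in the first case of Theorem~\ref{thm:main} is Haeupler's. The matching impossibility result is new, and it holds already for random errors. This proves his conjecture for random and oblivious errors.

\begin{theorem}\label{thm:bsc}
Over the binary symmetric channel with crossover probability $\eps$, the optimal rate of interactive coding is $1-\Theta(\sqrt\eps)$. This holds both for general and for alternating protocols.
\end{theorem}

Finally, the restriction to oblivious adversaries cannot be removed.

\begin{theorem}\label{thm:adaptive}
Let $k=2\lceil\eps^{-1/2}\rceil$. For every $\ell$ there is a protocol with $k$ messages of $\ell$ bits each such that the following holds as $\ell\to\infty$. Every simulation with private randomness that fails with probability $o(1)$ against fully adaptive adversaries with error fraction $\eps$ has rate $1-\Omega(\sqrt\eps)$.
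\end{theorem}

We consider binary protocols and make no claim about running time. We also do not decide whether Haeupler's factor $\sqrt{\log\log(1/\eps)}$ for fully adaptive adversaries is necessary.

\subsection{Further Related Works}
Rate $1-\Theta(H(\eps))$ is possible for alternating protocols over erasure channels and channels with feedback~\cite{GH17}. Deterministic schemes with rate approaching one appear in~\cite{GHKRW16,CS20}. A recent small-memory scheme~\cite{FHRW24} matches Haeupler's rate against adaptive adversaries. Efremenko, Kol, Paramonov and Saxena~\cite{EKPS23} showed that the rate stays bounded away from one if protocols with arbitrary speaking order must be simulated in a fixed order.

Our schemes build on several earlier ideas. Comparing hashes and backtracking is from~\cite{Sch92,Hae14}, and exchanging a short small-bias seed is from~\cite{Hae14}. Protecting low-rate control information by a tree code is in the spirit of~\cite{GHKRW16}. Using rateless codes and hiding control bits from the adversary are the two key ideas of~\cite{HV17}. Decoding a random rateless code by its empirical error rate goes back at least to~\cite{Shu03}. Our hard protocol is pointer chasing, as in~\cite{KR13}, and the tradeoff that we make rigorous is the heuristic one in~\cite[Section~3]{Hae14}. Bounding the information gained in one speak-or-listen round is as in~\cite{HIMS18}.

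\section{Preliminaries}
An $n$-round \emph{protocol} $\Pi$ is a binary tree of depth $n$ in which each internal node is owned by Alice or Bob. A party's input selects one outgoing edge at each of its nodes. The \emph{transcript} is the path that follows the selected edges. A path is \emph{consistent} with a party if it follows that party's selections, so a path from the root consistent with both is a prefix of the transcript. A \emph{message} is a maximal run of nodes with one owner along a path. The average message length is at least $\ell$ if every path has at most $n/\ell$ messages.

Logarithms are to base two, and $\bar H(x)=H(\min\{x,1/2\})$, which is concave and nondecreasing. We write $\HH$, $\II$ and $\KL$ for entropy, mutual information and relative entropy.

\subsection{Communication Channels}
We use the model of~\cite{GHS14,Hae14,HV17}. A \emph{simulation} of $\Pi$ runs for a fixed number $N$ of rounds, has rate $n/N$, and succeeds if both parties output the transcript. In each round, each party decides on its own whether to speak one bit or to listen. A speaking party hears nothing. If both listen, the adversary chooses what they hear, at no cost.

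An \emph{oblivious} adversary makes all its choices before the run. It picks at most $\eps N$ rounds in which the bit is flipped or replaced by a fixed value, and it picks the bits delivered when both parties listen. A \emph{fully adaptive} adversary has the same budget but sees all communication, including that of the current round. Formally, $R(\eps,\ell)$ is the supremum of the rates achievable against oblivious adversaries with failure probability $o(1)$ as $n\to\infty$.

\subsection{Tools}
An $h$-bit \emph{hash} of a string consists of $h$ inner products with fresh shared random strings, after injective padding to a common length. Distinct strings collide with probability $2^{-h}$.

\begin{fact}[Tree codes \cite{Sch96}]\label{fact:tree}
There is a finite alphabet over which ternary strings of any length can be encoded online, one symbol per symbol, as follows. If two strings of equal length first differ $d$ positions from the end, counting that position, then their encodings differ in at least $d/2$ positions.
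\end{fact}
If $e$ symbols are corrupted, then nearest-codeword decoding of the first $i$ symbols is wrong for at most $4e$ values of $i$. Indeed, each such $i$ ends an interval in which at least a quarter of the symbols are corrupted. Choosing these intervals greedily from the right gives a disjoint cover of all such $i$.

\begin{fact}[Small-bias spaces \cite{NN93}]\label{fact:bias}
For all $M$ and $\lambda>0$, a seed of $O(\log(M/\lambda))$ bits generates an $M$-bit string in which every nonempty parity has bias at most $\lambda$. Hence every affine subspace has probability within $\lambda$ of its density.
\end{fact}

\begin{fact}[Small-set expansion \cite{Bon70,OD14}]\label{fact:sse}
Let $u\in\{0,1\}^d$ be uniform, and let $\xi$ have independent bits equal to one with probability $\gamma\le1/2$. Every set $A$ of density $\mu$ satisfies
$\mu^2\le\Pr[u\in A,\ u\oplus\xi\in A]\le\mu^{1+\gamma}$.
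\end{fact}

\section{Warmup: Backtracking and Short Messages}\label{sec:warmup}
All our schemes repeat a short subroutine inside one backtracking loop. We extend $\Pi$ beyond round $n$ by letting Alice send zeros forever.

\begin{definition}\label{def:step}
A \emph{step} is an $r$-round protocol with shared randomness and $z$ \emph{marked} rounds. Each party starts with a string $T$ and outputs a \emph{block} $B$ of at most $r$ bits, truncated if necessary so that $TB$ is consistent with that party. Let $\alt(B)$ count the changes of speaker inside $B$. For a parameter $\omega\ge0$, the \emph{credit} of $B$ is
\[
\cred(B)=\min\{r,\ |B|+\omega(1+\alt(B)+|B|/\ell)\}.
\]
The \emph{score} is $\cred(B)$ if both parties output the same $B$, and $-4r$ otherwise. We call this an \emph{$(r,z,\omega,\Lambda)$-step}, for a nonnegative, concave, nondecreasing function $\Lambda$, if the expected score is at least $r-\Lambda(d)$ whenever both parties start from the same prefix of the transcript and $d$ rounds, none of them marked, are corrupted.
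\end{definition}

\begin{lemma}\label{lem:loop}
Suppose there is an $(r,z,\omega,\Lambda)$-step with $r\le\eps^{-2.2}$, and let $n\ge\eps^{-6}$. Put
\[
\alpha=\Lambda(\eps r)/r,\qquad \alpha'=\eps(z+1)+(\omega+1)/r+\omega/\ell,
\]
and suppose both are below a small constant. Then $\Pi$ has a simulation with shared randomness, rate at least $1-\alpha-O(\alpha')$, and failure probability $\exp(-\Omega(\eps^{5.2}n))$. Outside the steps, it uses the shared randomness only to compute $O(N/r)$ parities.
\end{lemma}
\begin{proof}
Each party keeps a stack of blocks, and at the end outputs the first $n$ bits of their concatenation. An \emph{iteration} begins with $c_0=O(1)$ control rounds. In these, each party sends a two-bit hash of its stack and the next tree-code symbol for the sequence of changes of its stack height. From the symbols received so far it decodes the other party's height. If the heights and the hashes agree, it runs the step from the concatenation of its stack and pushes the output. Otherwise it listens for $r$ rounds, and pops a block, if it has one, when its own height is at least the decoded one.

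Let $r'=r+c_0$ and $g=\lceil1/\eps\rceil$. We run $I$ iterations in groups of $g$. Each group is allotted $(g+2)r'$ rounds and starts after an independent shared delay, uniform in $\{0,\dots,2^{\lceil\log r'\rceil}-1\}$. Thus $N=Ir(1+O(\eps+1/r))$. Let $I$ be the least multiple of $g$ with $Ir(1-\alpha-C\alpha')\ge n$, for a large constant $C$. Since $gr\le\eps n$, the rate is as claimed.

Call an iteration \emph{hit} if one of its control or marked rounds is corrupted. Over the delay, a corrupted round falls on such a position with probability at most $2(z+c_0)/r'$. Hoeffding's inequality over the groups shows that $O(\eps(z+1)I)$ iterations are hit, except with probability $\exp(-\eps^3I)$. Fix such delays. Call an iteration \emph{bad} if it is hit or if a party decodes the wrong height. By Fact~\ref{fact:tree}, there are $O(\eps(z+1)I)$ bad iterations. Whether an iteration is bad is determined before its randomness is used.

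Let $\Phi$ be the total credit of the longest common bottom part of the two stacks, minus $2r$ for every other block on either stack. One iteration changes $\Phi$ by at most $6r$. Consider an iteration that is not bad and has $d_i$ corruptions.
\begin{itemize}
\item If the stacks are equal, $\Phi$ changes by the score of the step.
\item If the heights differ, the higher stack loses a block that is not common, and $\Phi$ gains $2r$.
\item If the heights agree but the stacks differ, $\Phi$ gains $4r$ with probability $3/4$ and loses $4r$ otherwise.
\end{itemize}
In each case the expected gain is at least $r-\Lambda(d_i)$. Concavity gives $\sum_i\Lambda(d_i)\le I\Lambda(\eps N/I)\le\alpha N$. By Azuma's inequality, except with probability $\exp(-\Omega(\eps^2I))$, the final potential is at least $Ir(1-\alpha-O(\alpha'))$. If the common blocks had fewer than $n$ bits in total, we would have $\Phi\le n+\omega(I+2n/\ell)$, contradicting the choice of $I$. The common blocks are consistent with both parties, so both outputs are correct. Finally, $\eps^3I\ge\eps^{5.2}n$.
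\end{proof}

Shared randomness is removed as in~\cite{Hae14}.

\begin{lemma}\label{lem:private}
Suppose an $N$-round simulation tolerates $\eps'N$ oblivious corruptions and uses shared randomness only by computing parities of a string of $N^{O(1)}$ bits. Suppose it computes at most $Q$ parities in every successful run. There is $N_0=O(Q+\eps N+\log N)$ such that, if $N_0\le N$ and $\eps(N+N_0)\le\eps'N$, then adding $N_0$ rounds gives a simulation with private randomness for error fraction $\eps$. The failure probability grows by at most $2^{-\eps N}$.
\end{lemma}
\begin{proof}
Alice picks a seed for Fact~\ref{fact:bias} with $\lambda=2^{-Q-\eps N}$. She sends it using a code of length $N_0\ge20\eps N$ and relative distance $1/4$, so Bob always decodes it. For fixed inputs and a fixed adversary, the rest of the run is a parity decision tree. Its at most $2^Q$ successful leaves are affine subspaces, and the probability of each changes by at most $\lambda$.
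\end{proof}

As a first example, run $\Pi$ without coding for $r=\lceil\eps^{-1/2}\rceil$ rounds. This is an $(r,0,0,\Lambda)$-step with $\Lambda(d)=5rd$. Lemma~\ref{lem:loop} with error fraction $2\eps$, followed by Lemma~\ref{lem:private}, recovers Haeupler's rate $1-O(\sqrt\eps)$ for all protocols. The same rate follows for the binary symmetric channel, which makes fewer than $2\eps N$ errors with probability $1-o(1)$.

\section{Conceptual Challenges and Key Ideas}
To reach $\ell=1/\eps$ we can spend only $O(\log\ell)$ rounds per message. This rules out both padding messages to long blocks and sending control bits at a steady pace, as is done in~\cite{HV17}. Instead, a sender transmits without interruption until its message could first have been decoded, and only then starts pausing to listen. The danger is that a cheap corruption leaves both parties speaking through a whole message. We prevent this with a \textbf{handshake}: a party begins a message only after hearing that the other is listening. When $\ell$ is close to $\eps^{-1/2}$, even $\log\ell$ rounds per message are too many. In that range, however, the random delays make control bits so hard to hit that short hashes suffice.

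For impossibility, the heuristic says that an error stays unnoticed until about one bit of redundancy has been sent, and that everything said meanwhile is useless. The difficulty is that a simulation need not follow the protocol tree, and its speaking order may itself depend on the inputs.

We analyze an \textbf{observer} who sees the channel but not the inputs. The overhead $N-n$ bounds two quantities: how far the channel bits are from uniform, and how much the observer learns about edges off the true path. If both are small, then during a typical window the channel bits form a nearly uniform string from which the observer decodes the next part of the transcript. This partitions the hypercube into tiny sets. By \textbf{small-set expansion}, noise often moves Alice's record of the window and Bob's record into different sets. Each party then behaves as in a noiseless run, but along a different branch, and one of them reveals many bits off the true path.

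\section{Main Result, Part I: Coding Schemes}

\subsection{Long Messages}
\begin{lemma}\label{lem:long}
Let $\eps^{-1/2}\le\ell\le\eps^{-1.1}$, and let $K$ be an integer with $4\le K\le\log(1/\eps)$. There is an $(r,4,\omega,\Lambda)$-step that uses $O(\log r)$ shared random bits, where $r=\Theta(\ell/\eps)$, $\omega=O(K\log\ell)$, and
\[
\Lambda(d)=(1+4/K)\,r\bar H(d/r)+4Kd+O(\eps r).
\]
\end{lemma}
\begin{proof}
\emph{The step.} Cut the continuation of $T$ into \emph{pieces} $M_1,M_2,\dots$, sent alternately by Alice and Bob. Each piece is the longest run of at most $\ell$ bits that its sender speaks next. A piece may be empty, but two consecutive pieces are not both empty.

Let $c=\lceil C\log\ell\rceil$ for a large constant $C$, and let $s=Kc$. The step consists of $\lceil\ell/(\eps s)\rceil$ \emph{frames} of $s$ rounds, followed by four marked rounds. The last $2c$ rounds of a frame form its \emph{call slot} and then its \emph{answer slot}, of $c$ rounds each. For now, the parties share a table of independent uniform words. For each frame $f$ it contains $a_f,a'_f\in\{0,1\}^c$, and a word $E(f,M)\in\{0,1\}^s$ for each string $M$ of at most $\ell$ bits. A party \emph{hears} $a_f$ or $a'_f$ if what it receives in the slot is within distance $c/4$ of that word.

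To \emph{answer calls} in frame $f$, a party listens to the call slot. If it hears $a_f$, it transmits $a'_f$ in the answer slot and starts receiving afresh from the next frame. Each party is in one of three modes.
\begin{itemize}
\item \emph{Sending $M$.} In each of the first $\lfloor|M|/s\rfloor$ frames, transmit all of $E(f,M)$. In later frames, transmit its first $s-2c$ bits and answer calls.
\item \emph{Receiving.} Listen, and answer calls. After a frame in which no call was heard, test every candidate $M$. Let $t$ be the number of bits that a sender of $M$ would have transmitted since receiving last started, and let $e$ count those that disagree with the received bits. If
\begin{equation}\label{eq:test}
t\,(1-\bar H(e/t))\ge|M|+c,
\end{equation}
accept $M$, compute one's own next piece, and start calling.
\item \emph{Calling.} Transmit $a_f$ in the call slot and listen to the answer slot. On hearing $a'_f$, start sending from the next frame.
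\end{itemize}
Initially Alice sends $M_1$ and Bob receives. In the marked rounds, each party reports modulo four how many pieces it knows, including the one it is sending or about to send. Both output the pieces that both know.

\emph{False tests.} In the \emph{ideal run}, a test is allowed to pass only if the tested word or piece is really being transmitted. Conditioned on the ideal run, the table entries involved in every other test are uniform and independent, since that run never read them. Such a test of a call or an answer passes with probability at most $e^{-c/8}$. Such a test of a candidate $M$ passes with probability at most $2^{-|M|-c}$, by~\eqref{eq:test} and the Chernoff bound. So the real run equals the ideal run except with probability $r(3e^{-c/8}+(\ell+1)2^{-c})\le\eps/2$.

This exceptional event depends only on the table, the first $r$ pieces and the adversary's choices. There are $2^{O(r\ell)}$ possibilities for the last two. We now apply Newman's argument~\cite{New91}. By Hoeffding's inequality and a union bound, there is a list of $O(r\ell/\eps^2)$ tables such that, for each possibility, at most an $\eps$ fraction of the list is exceptional. The parties choose their table from this list using $O(\log r)$ shared bits.

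\emph{Progress in the ideal run.} The two counts of known pieces always differ by one. If the larger final count is $i$, both parties output $B=M_1\cdots M_{i-1}$. At most $1+\alt(B)+|B|/\ell$ of these pieces are nonempty, so $i\le4(1+\alt(B)+|B|/\ell)$.

The frames split into at most $i$ \emph{streams} and at most $i$ \emph{handshakes}. A stream runs from the start of sending a piece until its acceptance. A handshake runs from there until the answer is heard. Acceptance requires $t>|M|$, so throughout a handshake the other party answers calls. Hence every frame of a handshake, except possibly the last, contains more than $c/4$ corruptions. All handshakes together last at most $si+4Kd$ rounds.

Consider a stream for $M$ with $F$ frames and $d'$ corruptions. Put $F_0=\lfloor|M|/s\rfloor$ and $\mathcal E=Fs\,\bar H(d'/(Fs))$. Suppose $F-1>F_0$. The test of $M$ failed after frame $F-1$, when $t=F_0s+(F-1-F_0)(s-2c)$. Since $t\bar H(e/t)$ is nondecreasing in both $t$ and $e$, this gives
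\[
(F-1-F_0)(s-2c)\le s+c+\mathcal E.
\]
Therefore $Fs\le|M|+4s+(1+4/K)\mathcal E$, which also holds if $F-1\le F_0$. By concavity, the quantities $\mathcal E$ sum to at most $r\bar H(d/r)$. The streamed pieces have total length at most $|B|+\ell$. Altogether,
\[
r-4\le|B|+\ell+5si+4Kd+(1+4/K)\,r\bar H(d/r).
\]
Take $\omega=20s$. The exceptional event lowers the expected score by at most $5\eps r$, and $\ell+4=O(\eps r)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:constant}]
The first inequality is Shannon's converse for a one-way protocol. Under random errors of any rate $\eps''<\eps$, each bit that Bob receives tells him at most $1-H(\eps'')$ bits about Alice's input.

For the second inequality, Section~\ref{sec:warmup} covers $\ell\le\eps^{-1/2}$, where $\beta\ge\sqrt\eps$. If $\ell>\eps^{-1.1}$, replace $\ell$ by $\lfloor\eps^{-1.1}\rfloor$, which changes $\beta$ by $O(\eps)$. Now use the step of Lemma~\ref{lem:long} in Lemma~\ref{lem:loop}, with error fraction $\eps'=\eps+\eps^{3/2}$. The loss is at most $(1+4/K)H(\eps)+O(K\beta)$. Only $O(N\log r/r)=O(\eps N)$ parities are used, so Lemma~\ref{lem:private} applies at a further loss of $O(\eps)$. Choose $K=\max\{4,\lceil\sqrt{H(\eps)/\beta}\,\rceil\}$.
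\end{proof}

\subsection{Messages of Intermediate Length}
\begin{lemma}\label{lem:mid}
Let $\ell$ be large and let $\kappa$ be an integer with $2\le\kappa\le\ell^{1/4}$. There is an $(r,z,\omega,\Lambda)$-step with $r=\Theta(\ell)$, $z=O(\kappa^2\log\ell)$, $\omega=O(\log\kappa)$ and $\Lambda(d)=O(d\ell/\kappa)$. It uses shared randomness only for hashing, and a party that computes $x$ hash bits outputs at most $r-x$ bits.
\end{lemma}
\begin{proof}
Let $h=\lceil\log\kappa\rceil$ and $s=\lceil\ell/\kappa\rceil$. The step consists of $\kappa$ \emph{ticks} of $s$ rounds and $2h$ final rounds. We mark the final rounds and the first $O(\kappa\log\ell)\le s/2$ rounds of every tick. The ticks are grouped into \emph{stretches}. Each stretch begins with a header that fits in the marked rounds and has two parts.
\begin{enumerate}
\item The parties exchange $h$-bit hashes of their records of the previous stretch, if there is one. Suppose the hashes differ. If that stretch was short, they discard it. If it was long, its speaker sends its syndrome under a BCH code correcting $\kappa$ errors, and the listener corrects its record. The syndrome has $O(\kappa\log\ell)$ bits.
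\item The owner of the next node announces, in $h$ bits, the largest $a$ such that it is the only speaker of $\Pi$ for the rest of this tick and the next $a-1$ ticks. The last tick of the step may not be included. If there is no such $a$, it announces zero.
\end{enumerate}
If $a\ge1$, the stretch is \emph{long}: that party speaks and the other listens until these $a$ ticks end. If $a=0$, the stretch is \emph{short}: they run $\Pi$ without coding until the current tick ends. The last tick is a short stretch and is checked in the final rounds. Each party outputs the concatenation of the stretches it kept.

Suppose no marked round is corrupted. The parties output the same correct block $B$ unless $d>\kappa$ or a hash collides on one of the at most $d$ corrupted stretches. This has probability at most $d/\kappa$, which costs $O(sd)$ in expected score. Otherwise the rounds not contributing to $B$ number $O(h)$ per stretch and $O(s)$ per corrupted stretch.

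It remains to count stretches. At most $d$ are discarded. By the maximality of $a$, a kept stretch that ends before the last two ticks has a change of speaker inside it or within the next $s$ bits of the transcript. Kept stretches have at least $s/2$ bits. So each change of speaker accounts for $O(1)$ of them, and only $O(1)$ of them are accounted for by changes beyond the end of $B$. Hence $r-|B|\le O(h)(1+\alt(B))+O(sd)$.
\end{proof}

\begin{proof}[Proof of achievability in Theorem~\ref{thm:main}]
Section~\ref{sec:warmup} covers $\ell\le\eps^{-1/2}$, and Theorem~\ref{thm:constant} covers $\ell\ge1/\eps$. In between, let $\kappa=\lceil2\eps\ell^2\rceil$. If $\kappa>\ell^{1/4}$, then Theorem~\ref{thm:constant} gives loss $O(\log\ell/\ell)=O(\log\kappa/\ell)$.

Otherwise use Lemma~\ref{lem:mid} in Lemma~\ref{lem:loop}, with error fraction $2\eps$. The loss is
\[
O(\eps\ell/\kappa+\eps\kappa^2\log\ell+\log\kappa/\ell)=O(\log\kappa/\ell).
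\]
In a successful run, each party's steps output at least $n$ bits, so it computes at most $N-n$ hash bits in them. Lemma~\ref{lem:private} therefore increases the loss by only a constant factor. In all cases the failure probability is $\exp(-\Omega(\eps^{5.2}n))\le\exp(-\eps^6n)$.
\end{proof}

\section{Main Result, Part II: Impossibility}\label{sec:lower}
The hard protocol is \emph{pointer chasing}. Alice and Bob alternate messages of exactly $\ell$ bits, with Alice first, and all selected edges are independent and uniform. Let $X$ and $Y$ be the inputs together with the private coins, and let $Z$ be the transcript. We take $n$ to be a multiple of $2\ell$ and let $n\to\infty$. Fix a simulation with $n\le N\le2n$ rounds and failure probability $o(1)$.

\subsection{The Observer}
In every round, each party \emph{emits a symbol}: the bit it transmits if it speaks, and a fresh uniform bit if it listens. A listening party receives the other's symbol plus a noise bit. The two noise bits of round $t$ are independently equal to one with probability $\gamma_t$, where the sequence $(\gamma_t)$ is chosen independently of the inputs. For the parties, this is the same as a random oblivious adversary who flips round $t$ with probability $\gamma_t$ and delivers uniform bits when both listen. After round $N$ we let both parties listen forever.

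The observer is shown any shared randomness, and then, in each round, Alice's symbol, Bob's symbol and the two noise bits. It is not told who speaks. What it has seen so far is its \emph{view}, and $\cF$ denotes the final view.

Each symbol $s$ is shown gradually. If $s=1$ has probability $\pi$ given the view, draw a real number uniformly from $[0,\pi)$ if $s=1$ and from $[\pi,1)$ otherwise. Show its binary digits one at a time until they determine $s$. To the observer each digit is a fair coin, so \emph{no conditional probability of an event about the inputs more than doubles from one moment to the next}. Once $s$ is determined, the digits say nothing further about the inputs. Stopping times refer to this sequence of views.

Each symbol depends only on one party's input, the earlier view and fresh coins. Hence \emph{$X$ and $Y$ are independent given the view} at any stopping time. Define
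\[
\Red=\sum_{\text{symbols }s}\big(1-\HH(s\mid\text{view before }s)\big),\qquad \Waste=\II(X,Y;\cF\mid Z).
\]

\begin{lemma}\label{lem:account}
The observer can guess $Z$ from $\cF$ with probability $1-o(1)$. There is $\Delta=2(N-n)+o(n)$ such that $\Red+\Waste\le\Delta$, and in expectation both parties listen in at most $\Delta$ of the $N$ rounds.
\end{lemma}
\begin{proof}
The two outputs are independent given $\cF$. A sample from the conditional law of Bob's output therefore agrees with Alice's output, and so with $Z$, with probability $1-o(1)$. By Fano's inequality, $\II(Z;\cF)\ge n-o(n)$.

A bit received by Bob is uniform given everything before it unless Alice speaks. By the chain rule, the information he gains about $X$, given $Y$ and the shared randomness, is at most the expected number of rounds in which only Alice speaks. By Fano's inequality this information is at least $\HH(Z\mid Y)-o(n)=n/2-o(n)$. The same holds with the roles exchanged. So the expected number $U$ of rounds with exactly one speaker is at least $n-o(n)$, which gives the last claim.

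The expected number of spoken symbols is at most $2N-U$. Given $X$, $Y$ and the view, a spoken symbol is determined and any other symbol is uniform. So this expected number equals
\[
\sum_s\big(1-\HH(s\mid\text{view},X,Y)\big)=\Red+\II(X,Y;\cF)=\Red+\II(Z;\cF)+\Waste.\qedhere
\]
\end{proof}

Fix $m\ge3$ dividing $n$, and let $J=n/m$. \emph{Level} $j$ consists of the nodes at depth $jm$, and $V_j$ is the node of level $j$ on $Z$. From now on, \emph{child} and \emph{parent} refer to consecutive levels, and $w^-$ is the parent of $w$.

Write $X\sim v$ if the path to $v$ is consistent with Alice. Given a view, let $q_A(v)=\Pr[X\sim v]$, and define $q_B(v)$ likewise. Then $q(v)=q_A(v)q_B(v)$ is the probability that $Z$ passes through $v$. Let $X_v$ be Alice's selections in the subtree of $v$ above the next level. Let $D_A(v)$ be the relative entropy, with respect to the uniform distribution, of $X_v$ given the view and $X\sim v$. Define $Y_v$ and $D_B(v)$ likewise, and put
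\[
\ww(v)=q_A(v)(1-q_B(v))D_A(v)+q_B(v)(1-q_A(v))D_B(v).
\]
Let $\ww_j(\tau)$ be the sum of $\ww(v)$ over level $j$ at the stopping time $\tau$. If $\tau=\infty$, it is evaluated at the final view.

\begin{lemma}\label{lem:waste}
For all stopping times $\tau_0,\dots,\tau_{J-1}$, we have $\sum_j\E\,\ww_j(\tau_j)\le\Waste$.
\end{lemma}
\begin{proof}
Let $T_j$ be the collection of all $X_v,Y_v$ with $v$ in level $j$, and let $O_j$ be the part with $v\ne V_j$. The chain rule gives $\Waste\ge\sum_j\II(O_j;\cF\mid Z,T_{<j})$. Given $Z$ and $T_{<j}$, the collection $O_j$ is uniform. Let $d(\cdot)$ denote relative entropy with respect to the uniform distribution, conditioned on $\cF$, $Z$ and $T_{<j}$. By superadditivity,
\[
\II(O_j;\cF\mid Z,T_{<j})=\E\,d(O_j)\ge\sum_{v\text{ in level }j}\E\big[\one_{v\ne V_j}\,(d(X_v)+d(Y_v))\big].
\]
The event $E_v=\{X\sim v,\ Y\not\sim v\}$ is determined by $T_{<j}$ and implies $v\ne V_j$. By convexity, $\E[\one_{E_v}d(X_v)]$ can only decrease if we condition on just $E_v$ and the view at $\tau_j$. By the independence of $X$ and $Y$, it then becomes $\E[q_A(v)(1-q_B(v))D_A(v)]$. The term for $Y_v$ is symmetric.
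\end{proof}

Suppose Alice owns $m_A$ of the $m$ layers below $v$ and Bob owns $m_B$. A uniform $X_v$ is consistent with a given child of $v$ with probability $2^{-m_A}$. Let $\cL$ be a set of children of $v$, and suppose that, given the view and $X\sim v$, Alice is consistent with one of them with probability at least $\pi$. If $|\cL|\le2^{m_A}$, data processing gives
\begin{equation}\label{eq:list}
D_A(v)\ge\pi(m_A-\log|\cL|)-1.
\end{equation}
The same holds for Bob. Taking $\cL=\{w\}$ for a child $w$, and writing $x^+=\max\{x,0\}$, we get
\begin{equation}\label{eq:child}
\ww(v)\ge(1-q_B(v))\,(q_A(w)m_A-1)^++(1-q_A(v))\,(q_B(w)m_B-1)^+.
\end{equation}

For $j\ge1$, let $b_j$ be the first moment at which some node of level $j$ has $q\ge1/4$, and let $v_j$ be such a node. Then $b_1\le b_2\le\cdots$. By Lemma~\ref{lem:account}, $b_J$ is finite with probability $1-o(1)$. Since probabilities at most double, \emph{every node of level $j$ has $q\le1/2$ up to and including the moment $b_j$.}

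\subsection{Typical Windows}
In the rest of this section, $m$ is a multiple of $32\ell$ and exceeds a large constant, so $m_A=m_B=m/2$. Let $g=m/32$ and $\delta=\Delta/n$, and let $L$ be a multiple of $m$. We consider two kinds of noise.
\begin{itemize}
\item \emph{Random noise.} Here $\gamma_t=\eps$ for all $t$. We put $p=1$, $\gamma=\eps$ and $\zeta=\eps L$.
\item \emph{Burst noise}, with parameters $p$ and $\gamma$. After each round whose number is a multiple of $g$, independently with probability $p$, a burst begins and covers the next $L$ rounds. The observer is told when it begins. Covered rounds have $\gamma_t=\gamma$, and the others have $\gamma_t=0$. We put $\zeta=pL/m$.
\end{itemize}
Let $\eta=\delta+1/m+\zeta$, and assume that $\eta$ is below a small constant. Let $\sigma_j$ be the end of the first round, at or after $b_j$, whose number is a multiple of $g$. The next $L$ rounds are the \emph{window} of level $j$. Call $j$ \emph{ready} if $\sigma_j<b_{j+1}$ and no earlier burst extends past $\sigma_j$. Given a view at $\sigma_j$ for which $j$ is ready, the window is noiseless with probability at least $1/2$. Also, with probability at least $p$, its $2L$ noise bits are drawn independently with parameter $\gamma$.

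Fix such a view. Call a node of level $j+1$ \emph{light} if $q\le2^{-m/8}$ in this view. Let $P$ be the law of the string $u\in\{0,1\}^{2L}$ of symbols in a noiseless window, and let $q_u$ be the value of $q$ after $u$. Call $u$ \emph{decisive} if some node $w$ of level $j+2$ has a light parent and $q_u(w)\ge3/4$. With $\mu$ the uniform distribution, put
\[
\theta=P(u\text{ is not decisive}),\qquad\rho=\KL(P\,\|\,\mu).
\]
We set $\theta=\rho=0$ if $j$ is not ready.

From now on, probabilities also include a uniform choice of $j\in\{1,\dots,J-3\}$. Let $\pi(L)$ be the probability that $b_{j+3}$ is finite and falls more than $L$ rounds after $b_j$. These gaps sum to at most $3N$ over all $j$, so their mean is at most $7m$. Hence
\begin{equation}\label{eq:gaps}
\pi(L)\le7m/L,\qquad\sum_{i\ge0}2^i\,\pi(2^im)\le14.
\end{equation}

\begin{lemma}\label{lem:window}
The level $j$ is ready with probability $1-O(\eta)$. Moreover, $\E\theta\le2\pi(L)+O(\eta)$ and $\E\rho=O(\delta L)$.
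\end{lemma}
\begin{proof}
By Lemmas~\ref{lem:account} and~\ref{lem:waste}, $\ww_j(\tau_j)$ has mean $O(\delta m)$ for any stopping times $\tau_j$. Terms $o(1)$, such as the probability that $b_J=\infty$, are absorbed in $1/m$.

\emph{The node $V_{j+1}$ is light.} At $b_j$, for $v$ in level $j$, let $\cL_v$ be the set of its children with $q>2^{-m/4}$. Let $\pi_v$ be the probability that $V_{j+1}\in\cL_v$ given $V_j=v$. By~\eqref{eq:list}, both $D_A(v)$ and $D_B(v)$ are at least $\pi_vm/4-1$. Also,
\[
q_A(v)(1-q_B(v))+q_B(v)(1-q_A(v))\ge q(v)(1-q(v))\ge q(v)/2.
\]
Thus $2\ww_j(b_j)\ge\frac m4\sum_vq(v)\pi_v-1$. So $q(V_{j+1})\le2^{-m/4}$ at $b_j$, except with probability $O(\eta)$.

At most $2g$ symbols are revealed between $b_j$ and $\sigma_j$. Given the noise, $q$ grows by at most the reciprocal of the probability of the revealed string. This factor exceeds $2^{m/8}$ with probability at most $2^{2g-m/8}=2^{-m/16}$. Hence $V_{j+1}$ is light, except with probability $O(\eta)$.

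\emph{Readiness.} Suppose $b_{j+1}\le\sigma_j<\infty$. Given the view at $b_{j+1}$, with probability at least $1/4-2^{-m/8}\ge1/8$ the node $v_{j+1}$ equals $V_{j+1}$ and is not light at $\sigma_j$. So this case has probability $O(\eta)$. The levels with $\sigma_j<b_{j+1}$ have distinct values of $\sigma_j$. In expectation, $O((N/g)(pL/g))=O(\zeta J)$ of the possible values lie inside a burst. This proves the first claim.

\emph{Decisiveness.} At $b_{j+3}$, apply~\eqref{eq:child} with $w=v_{j+3}$. It gives
\[
\ww_{j+2}(b_{j+3})\ge(1-q(w^-))(m/8-1).
\]
So the observer's guess $w^-$ for $V_{j+2}$ is wrong with probability $O(\delta)$. Except with probability $\pi(L)+o(1)$, this guess is made by the end of the window. If the guess then has $q<3/4$, it is wrong with conditional probability more than $1/4$. Therefore $q(V_{j+2})\ge3/4$ at the end of the window, except with probability $\pi(L)+O(\eta)$. If this holds, $V_{j+1}$ is light and the window is noiseless, then $u$ is decisive. A ready window is noiseless with probability at least $1/2$, so the bound on $\E\theta$ follows.

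\emph{Redundancy.} By the chain rule, a ready window contributes at least $\rho/2$ to $\Red$, conditioned on the view at its start. Each round lies in at most $L/g+1$ ready windows. So $\E\rho=O((L/m)\Delta/J)=O(\delta L)$.
\end{proof}

\subsection{The Effect of Errors}
Fix a view at $\sigma_j$ for which $j$ is ready. For $u=(u^A,u^B)$, let $2^{-L}f_A(u)$ be the probability that Alice emits $u^A$ when the symbols delivered to her are $u^B$. Define $f_B$ symmetrically. Then $P=\mu f_Af_B$, and both $\mu f_A$ and $\mu f_B$ are probability distributions. Let $G$ be the set of decisive $u$ with $f_A(u)\ge1/16$ and $f_B(u)\ge1/16$.

\begin{lemma}\label{lem:dense}
We have $1-\mu(G)\le\theta+6\sqrt\rho$, and also $\mu(G)\ge(3/4-\theta)\,2^{-8(\rho+1)}$.
\end{lemma}
\begin{proof}
Note that $\rho=\KL(P\|\mu f_A)+\KL(P\|\mu f_B)$. By Pinsker's inequality, each of $\mu$, $\mu f_A$ and $\mu f_B$ is within total variation distance $\sqrt\rho$ of $P$. Hence $\frac{15}{16}\mu(f_A<1/16)\le2\sqrt\rho$, and likewise for $f_B$. The strings that are not decisive have $\mu$-measure at most $\theta+\sqrt\rho$. This gives the first bound.

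Since $\mu f_B$ has total mass one, $P(f_A<1/16)\le1/16$, and likewise for $f_B$. The positive part of $\log(f_Af_B)$ has mean at most $\rho+1$ under $P$. So it exceeds $8(\rho+1)$ with probability at most $1/8$. Thus a subset of $G$ of $P$-measure at least $3/4-\theta$ has $P\le2^{8(\rho+1)}\mu$.
\end{proof}

\begin{lemma}\label{lem:error}
Let $\gamma\le1/2$, and put
\[
\Gamma=\max\Big\{\mu(G)\big(\mu(G)-2^{-\gamma m/10}\big),\ \ \mu(G)\big(1-2^{-\gamma m/10}\big)-2L\gamma\,(1-\mu(G))\Big\}.
\]
Given the view, the expectation of $\ww_{j+1}$ at the end of the window is $\Omega(p\,\Gamma m)$.
\end{lemma}
\begin{proof}
For $u\in G$, let $w(u)$ be the node that makes $u$ decisive, and let $v(u)$ be its parent. Put $G_v=\{u\in G:v(u)=v\}$. We have $q(v)\ge\frac34P(G_v)$ and $\mu(G_v)\le256\,P(G_v)$. Since $v$ is light, $\mu(G_v)\le2^{-m/10}$.

Draw $u\sim\mu$, let $\xi$ have independent bits with parameter $\gamma$, and put $u'=u\oplus\xi$. Call the pair $(u,u')$ \emph{split} if $u,u'\in G$ and $v(u)\ne v(u')$. By Fact~\ref{fact:sse}, $u$ and $u'$ lie in the same $G_v$ with probability at most $\mu(G)2^{-\gamma m/10}$. They both lie in $G$ with probability at least $\mu(G)^2$. This last probability is also at least $\mu(G)-2L\gamma(1-\mu(G))$, because $u'$ is uniform given $\xi$ and $\Pr[\xi\ne0]\le2L\gamma$. So the pair is split with probability at least $\Gamma$.

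Now run the window with noise $\xi$. Let Alice's \emph{record} consist of her symbols as emitted and Bob's symbols with noise added, and define Bob's record symmetrically. If her record is $u$, then his is $u'=u\oplus\xi$. This happens with probability $\mu(u)f_A(u)f_B(u')$. In that event, $X$ is distributed as after the noiseless window $u$, and $Y$ as after the noiseless window $u'$. The records are therefore split with probability at least $\Gamma/256$.

Suppose they are split and the paths to $v(u)$ and $v(u')$ diverge at a node of Alice. She cannot be consistent with both, and $q_A(v(u))\ge3/4$. So $q_A(v(u'))\le1/4$. But $q_B(w(u'))\ge3/4$, and~\eqref{eq:child} gives $\ww(v(u'))\ge\frac34(3m/8-1)$. If the paths diverge at a node of Bob, the same bound holds for $\ww(v(u))$. Finally, noise of this kind occurs with probability at least $p$.
\end{proof}

By Lemmas~\ref{lem:account}, \ref{lem:waste} and~\ref{lem:error}, if with probability at least $1/2$ the level $j$ is ready and $\Gamma\ge\Gamma_0$, then
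\begin{equation}\label{eq:conclude}
\delta=\Omega(p\,\Gamma_0).
\end{equation}

\begin{lemma}\label{lem:bounds}
Suppose $1/m$ and $\eps m$ are below a small constant.
\begin{enumerate}
\item A simulation for the binary symmetric channel has $\delta=\Omega(\min\{1/m,\ \eps m\})$.
\item If $\eps m^2$ exceeds a large constant, then a simulation for oblivious adversaries has $\delta=\Omega(\log(\eps m^2)/m)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Use random noise, for which the function $\pi$ does not depend on the choice of $L$. By~\eqref{eq:gaps}, there is $L=2^im$ with $i\le14\cdot10^4$ and $\pi(L)\le10^{-4}m/L$. In particular, $L=O(m)$. Suppose $\delta m$ is below a sufficiently small constant. By Lemma~\ref{lem:window} and Markov's inequality, with probability at least $1/2$ the level $j$ is ready and both $\theta$ and $6\sqrt\rho$ are at most $m/(400L)$. Then $1-\mu(G)\le m/(200L)$. Since $1-2^{-x}\ge x/2$ on $[0,1]$,
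\[
\Gamma\ge0.99\,\eps m/20-\eps m/100\ge\eps m/30.
\]
So~\eqref{eq:conclude} gives $\delta=\Omega(\eps m)$.

(2) Use burst noise with $L=1000m$. Let $1\le h\le\log m$, and suppose $\delta\le h/m$. Provided $\zeta$ is small, Lemma~\ref{lem:window} and~\eqref{eq:gaps} show that with probability at least $1/2$, the level $j$ is ready, $\theta\le1/4$ and $\rho=O(h)$. Then $\mu(G)\ge2^{-Ch}$ by Lemma~\ref{lem:dense}, for an absolute constant $C$ that does not depend on $p$ or $\gamma$. Choose
\[
\gamma=\frac{10(Ch+1)}{m},\qquad p=\frac{\eps g}{2\gamma L}=\Theta(\eps m/h).
\]
Then $\gamma\le1/2$ and $\zeta=O(\eps m)$ is small. The expected number of flips is at most $\eps N/2+O(L)$. The bursts are independent and of bounded length, so there are at most $\eps N$ flips with probability $1-o(1)$. The simulation therefore still fails with probability $o(1)$.

We have $\Gamma\ge2^{-2Ch-1}$, so~\eqref{eq:conclude} gives $h/m\ge\delta=\Omega(\eps m\,2^{-2Ch}/h)$. Hence $\eps m^2\le2^{O(h)}$. This is false when $h$ is a small constant times $\log(\eps m^2)$.
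\end{proof}

\begin{proof}[Proof of impossibility in Theorems~\ref{thm:main} and~\ref{thm:bsc}]
Recall that $\delta=2(N-n)/n+o(1)$. A simulation for oblivious adversaries also works over the binary symmetric channel with parameter $\eps/2$, so part (1) of Lemma~\ref{lem:bounds} applies to it as well.

If $\ell\le\eps^{-1/2}$, take $m=\Theta(\eps^{-1/2})$ to be a multiple of $32\ell$. Part (1) gives loss $\Omega(\sqrt\eps)$. For $\ell=1$ this completes Theorem~\ref{thm:bsc}.

If $\eps^{-1/2}\le\ell\le c/\eps$ for a small constant $c$, take $m=32\ell$. Part (1) gives loss $\Omega(1/\ell)$. Part (2) gives $\Omega(\log(\eps\ell^2)/\ell)$ once $\eps\ell^2$ is large.

If $\ell\ge c/\eps$, the claimed loss is $O(H(\eps))$, and Shannon's bound in Theorem~\ref{thm:constant} suffices.
\end{proof}

\section{Fully Adaptive Adversaries}
We prove Theorem~\ref{thm:adaptive} for pointer chasing with $k=2\lceil\eps^{-1/2}\rceil$ messages. Thus $n=k\ell$, and now $\ell\to\infty$. Suppose $N\le n+c\ell$ for a sufficiently small constant $c$. We derive a contradiction by impersonating Alice from a moment when she has almost finished a message.

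We use the observer with $m=\ell$, so each level is one message $Z_j$, which is Alice's for odd $j$. Suppose the last message on the path to $w$ is Alice's and $q_A(w)\ge1/4$. Then $q_B(w)=q_B(w^-)$, and~\eqref{eq:child} gives
\begin{equation}\label{eq:one}
1-q_B(w)\le5\,\ww(w^-)/\ell.
\end{equation}
The same holds with the roles exchanged.

First consider a run without noise, in which $\Delta\le3c\ell$. For odd $j$, let $S_j$ count the rounds in which Bob listens, from the round containing $b_j$ through the round containing $b_{j+1}$. Set $S_j=0$ if $b_{j+1}=\infty$.

\begin{lemma}\label{lem:quiet}
In the run without noise, $\sum_{j\text{ odd}}\E[\one_{V_j=v_j}S_j]=O(\Delta+k)$.
\end{lemma}
\begin{proof}
Rounds in which both listen contribute at most $\Delta$, and the rounds containing the $b_j$ contribute at most $k$. Every other counted round has a symbol $s$ spoken by Alice that begins at or after $b_j$ and before $b_{j+1}$. Fix the view before a symbol of Alice that begins in this interval, and let $\chi=\one_{V_j=v_j}$. Given this view,
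\begin{align*}
\Pr[\chi=1,\ \text{Alice speaks}]&=\Pr[\chi=1]\,\big(1-\HH(s\mid\chi=1,X,Y)\big)\\
&\le\big(1-\HH(s)\big)+\II(\chi;s)+\II(X,Y;s\mid V_j)\\
&=\big(1-\HH(s)\big)+\II(\chi;s)+\II(X,Y;s\mid Z)+\sum_{i>j}\II(Z_i;s\mid V_{i-1}).
\end{align*}
Sum over all such symbols and take expectations. The first and third terms contribute at most $\Red+\Waste$. The second contributes at most one for each $j$. In the last sum, the terms with $i$ even vanish, because $Z_i$ is then Bob's message.

Fix an odd $i\ge3$. The symbols contributing to its term begin before $b_{i-1}$. Let $\tau$ be the earlier of $b_{i-1}$ and the end of the run. By the chain rule, these symbols contribute at most
\[
1+\E\sum_{v\text{ in level }i-1}q(v)\min\{\ell,D_A(v)\},
\]
evaluated at $\tau$. The added one covers a symbol in progress at $\tau$. If $q_B(v)\le3/4$, then $q(v)D_A(v)\le4\ww(v)$. Otherwise $q_A(v)\le2/3$, since $q(v)\le1/2$, and then~\eqref{eq:one} with the roles exchanged gives $\ell\le15\ww(v^-)$. So the inner sum is at most $4\ww_{i-1}(\tau)+15\ww_{i-2}(\tau)$. Summing over odd $i$ and applying Lemma~\ref{lem:waste} completes the proof.
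\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:adaptive}]
By Lemma~\ref{lem:quiet}, some odd $j$ has $\E[\one_{V_j=v_j}S_j]=O(c\ell/k+1)$. Since $\eps N\ge\ell/k$, we get $\Pr[V_j=v_j,\ S_j>\eps N]=O(c)$.

At $b_j$, inequality~\eqref{eq:one} shows that $q_B(v_j)\ge3/4$, and hence $q_A(v_j)\le2/3$, except with probability $O(c)$. At $b_{j+1}$, apply it to $v_{j+1}$ and to $v_{j+1}^-$. This bounds $1-q(v_{j+1}^-)$ by $5(\ww_j+\ww_{j-1})/\ell$, so $v_{j+1}^-=V_j$ except with probability $O(c)$. It follows that $v_{j+1}^-=v_j$ with probability at least $1/4-O(c)$. Given this, $V_{j+1}=v_{j+1}$ with probability at least $1/4$. Therefore the event
\[
\cA=\{q_A(v_j)\le2/3\text{ at }b_j,\quad V_j=v_j,\quad V_{j+1}=v_{j+1},\quad S_j\le\eps N\}
\]
has probability at least $1/20$ in the run without noise.

\emph{The attack.} The adversary generates the symbols of listening parties and the observer's digits itself, and makes no corruptions until $b_j$. At that moment it samples an \emph{impostor} $X'$ from the law of $X$ given the view and $X\sim v_j$. If a symbol of Alice is in progress, the impostor's version of it is sampled too. From this round on, the adversary delivers the impostor's symbols to Bob and feeds Bob's symbols to the impostor. It also runs a second observer on this conversation. It stops when the second observer reaches $b_{j+1}$, or when Bob has listened $\lfloor\eps N\rfloor$ times. This respects the budget.

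Given the view at $b_j$, and until it is stopped, the impostor's conversation is distributed as the run without noise conditioned on $X\sim v_j$. It is also independent of the real $X$. So with probability at least $\frac1{20}\cdot\frac13$, the conversation satisfies $\cA$ while $X\not\sim v_j$. In that case the second observer names a node $w$ of level $j+1$ with $Y\sim w$ and $X\not\sim w^-$.

\emph{Accounting for the attacked run.} Show the real observer the impostor, the second observer's view, and the rounds of the attack in which Bob listens. The first two are independent of the inputs given what the observer has already seen. The last depends only on $Y$ and the view. So $X$ and $Y$ remain conditionally independent, and Lemma~\ref{lem:waste} still holds. By~\eqref{eq:child} at the final view,
\[
\Waste\ge\E\big[(1-q_A(w^-))(q_B(w)\ell-1)^+\big]\ge\ell/60-1,
\]
where the integrand is zero if no node was named.

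On the other hand, list the rounds of the attack in which Bob listens, together with the bits delivered to him in them. This list has at most $\eps N$ entries, so its entropy is $O(H(\eps)N)$. It is the only new source of information about the inputs, for the observer or for Bob. Adding it to the two chain-rule estimates in the proof of Lemma~\ref{lem:account} gives
\[
\Waste\le2(N-n)+O(H(\eps)N)+o(n)\le\big(3c+O(\sqrt\eps\log(1/\eps))\big)\ell.
\]
For small $c$ and $\eps$, the two bounds contradict each other. Hence $N>n+c\ell=n(1+\Omega(\sqrt\eps))$.
\end{proof}

\end{document}
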